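# LOOPS ARE THE ONLY OBSTRUCTION TO THE TOPOLOGICAL MATING OF TAME POLYNOMIALS

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that two critically finite polynomials of the same degree are topologically mateable if and only if no ray class contains a loop. This was known in degree two, and for hyperbolic polynomials. The criterion is proved for a much larger class of polynomials with locally connected Julia sets. It includes geometrically finite polynomials, real polynomials with real critical points and, subject to one further necessary condition, polynomials without recurrent critical points. Thurston's theorem is not used.

## Introduction

Throughout, $P$ and $Q$ are monic polynomials of degree $d\ge 2$ with connected and locally connected Julia sets $J_P$, $J_Q$. Let $\gamma_P(x)$ be the landing point of the external ray of $P$ with angle $x\in\mathbf T=\mathbf R/\mathbf Z$, and define $\gamma_Q$ similarly. Following Douady and Hubbard **[D]**, glue the two filled Julia sets by identifying $\gamma_P(x)$ with $\gamma_Q(-x)$. If the result is a sphere, $P$ and $Q$ are *topologically mateable*.

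The *ray graph* has the points of $J_P\sqcup J_Q$ as vertices, and an edge from $\gamma_P(x)$ to $\gamma_Q(-x)$ for each angle $x$. Its components are the *ray classes*, and a cycle in it is a *loop*. A loop prevents mating. The problem is whether anything else does (see **[B+]**, **[P-M]**). The difficulty is that ray classes might be trees of unbounded diameter, and the quotient then need not be Hausdorff.

For critically finite polynomials of degree two, loops are the only obstruction, by the work of Rees, Tan Lei and Shishikura (**[R1]**, **[TL]**, **[Sh]**). Their proof first produces a rational map from Thurston's theorem. This route is closed in higher degree, where a topological mating need not be equivalent to a rational map **[S-T]**. The closest result to ours is that of Bartholdi and Dudko **[B-D]**: in any degree, two *hyperbolic* critically finite polynomials are topologically mateable if and only if there is no periodic loop.

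Epstein asked for a construction of topological matings which avoids Thurston's theorem. Jung **[J]** gave one for certain quadratic families, some with infinite critical orbits. Ray connections of critically finite quadratic polynomials are studied by means of automata in **[So]**, and infinite analogues of them, for expanding Thurston maps, appear in **[L]**. We know of no earlier proof of the criterion even for strictly preperiodic cubic polynomials.

Our method has parallels with Rees's analysis of nonrational branched coverings **[R2]**. She restricts an iterate to an invariant piece, separates the case of degree one from that of higher degree, and turns homotopy information into actual invariant curves. We do the same with a measured foliation built from long ray connections. The three chapters are as follows.

*Chapter 1: Terminal Critical Points.* We find the only way in which two rays landing together can become close under iteration. This leads to the definition of a tame pair and to the main result, the Loop Theorem (1.7). The Tameness Proposition (1.8) supplies the classes mentioned in the abstract.

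*Chapter 2: The Shallow Walk Theorem.* With no hypothesis on the critical points, long ray connections whose consecutive rays stay apart under iteration force a loop. In higher degree we use expansion on a lattice, in the manner of Franks **[Fr]** and of **[R2]**, 2.10. In degree one we count singularities, as in **[R2]**, 3.3.

*Chapter 3: Proof of the Loop Theorem.* For a tame pair, all long ray connections are reduced to those of Chapter 2. The induction over critical points is in the spirit of Mañé's treatment of nonrecurrence **[Ma]**.

## Chapter 1. Terminal Critical Points

### 1.1. Notation

Let $\sigma(x)=dx$ on $\mathbf T$, and let $|x-y|$ denote distance in $\mathbf T$. Write $x\sim_P y$ if $\gamma_P(x)=\gamma_P(y)$, and $x\sim_Q y$ if $\gamma_Q(-x)=\gamma_Q(-y)$. The *angles* of a vertex are the edges which meet it. An angle is *biaccessible for $P$* if its $\sim_P$-class has more than one element. We use the following standard facts, for both polynomials (**[Mi]**, **[K]**).

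a) The relation $\sim_P$ is closed. Its classes are finite, and have disjoint convex hulls in the disc. So only countably many classes have more than two elements.

b) The map $\sigma$ sends the angles of $z$ onto those of $P(z)$. It does so injectively unless $z$ is critical.

c) An angle is preperiodic exactly when its landing point is. All angles of such a point have the same preperiod and eventual period. So a ray class containing a preperiodic angle is finite, and all its angles have the same preperiod.

### 1.2. Epstein's Criterion

The following is in **[P-M]**, Propositions 4.3 and 4.12. See also **[J]**.

*If all ray classes are trees, of uniformly bounded diameter, then $P$ and $Q$ are topologically mateable. If there is a loop, or an infinite ray class, then they are not.*

### 1.3. Links and Walks

A *link* is an ordered pair $(x,y)$ with a *type*, $P$ or $Q$, such that $x\sim_Py$ or $x\sim_Qy$ respectively. Its *length* is $|x-y|$. It is *degenerate* if $x=y$, and *critical* if $x\ne y$ but $\sigma x=\sigma y$. A critical link joins two angles of a critical point.

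A critical point in $J_P$ or $J_Q$ is *terminal* if its critical value has exactly one angle. A critical link at such a point is a *terminal link*. There are finitely many of these.

A *walk* is a sequence of angles in which consecutive terms form links of alternating types. Images of walks under $\sigma$, and limits of walks, are walks. A walk is *reduced* if it has no degenerate link. Reduced walks are just the paths without backtracking in the ray graph. So if there is no loop, a reduced walk repeats no angle and no vertex.

**1.4. Lemma.** *There is $\varepsilon_0\in(0,1/2d)$ with the following property. Let $(x,y)$ be a link with $0<|\sigma x-\sigma y|<\varepsilon_0$, and let $I$ be the shorter closed arc between $\sigma x$ and $\sigma y$. Then one of the following holds.*

*(i) The angles $x$, $y$ are the ends of a component of $\sigma^{-1}I$.*

*(ii) There is a terminal link $(a,b)$ of the same type, with $\sigma a\in I$ and $|x-a|,\ |y-b|\le |I|/d$.*

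*Proof.* Suppose the type is $P$. Take $\varepsilon_0$ less than the distance between any two angles of the same critical value. For each bounded Fatou component containing a critical value, fix angles of three distinct boundary points, and take $\varepsilon_0$ less than their mutual distances also.

Then $z=\gamma_P(\sigma x)$ is not a critical value. The rays $\sigma x$, $\sigma y$, together with $z$, bound an open sector $W$ corresponding to $I$. If $W$ contains no critical value, then each component of $P^{-1}\overline W$ is mapped homeomorphically. By 1.1 b), this gives (i).

Otherwise $W$ contains a critical value. By the choice of $\varepsilon_0$, it lies in $J_P$ and has a single angle $\theta\in I$. Let $a$, $b$ be the preimages of $\theta$ in the components of $\sigma^{-1}I$ containing $x$, $y$. If $a=b$, we have (i). If not, $(x,y)$ is within $|I|/d$ of $(a,b)$. There are finitely many possible pairs $(a,b)$, and $\sim_P$ is closed. So $a\sim_Pb$ if $\varepsilon_0$ is small enough, and (ii) holds. ∎

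**1.5. Lemma.** *Let $(x,y)$ be a link and $m<n$. Suppose that*
$$|\sigma^mx-\sigma^my|\ge\varepsilon_0,\qquad 0<\varepsilon=|\sigma^nx-\sigma^ny|<\varepsilon_0 .$$
*Then there are $s$, with $m\le s<n$, and a terminal link $(a,b)$ of the same type, such that*
$$|\sigma^sx-a|,\quad|\sigma^sy-b|,\quad|\sigma^nx-\sigma^{n-s}a|\ \le\ \varepsilon .$$

*Proof.* Apply 1.4 at the times $n-1,n-2,\dots$. Alternative (i) divides the length by $d$, so it cannot hold all the way down to time $m$. Let $s$ be the first time reached at which it fails. The short arc at time $s+1$ contains $\sigma a$, and $\sigma^{n-s-1}$ maps it onto the short arc at time $n$. ∎

Lengths less than $\varepsilon_0$ are multiplied by $d$ under $\sigma$. So a link with no degenerate image has length at least $\varepsilon_0$ at arbitrarily large times.

### 1.6. Tame Pairs

Let $O(a)$ be the closure of $\{\sigma^ka:k\ge1\}$. For terminal links $\alpha$ and $\alpha'=(a',b')$, write $\alpha'\to\alpha$ if there is a finite reduced walk such that

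- its first link is $\alpha$;
- its last link, which may be $\alpha$ itself, is not of the same type as $\alpha'$;
- its last angle lies in $O(a')$.

**Definition.** The pair $(P,Q)$ is *tame* if the ray classes of terminal critical points are finite, and the relation $\to$ has no cycle.

**1.7. The Loop Theorem.** *For a tame pair, the following are equivalent.*

*a) $P$ and $Q$ are topologically mateable.*

*b) No ray class contains a loop.*

*c) The ray classes are trees of uniformly bounded diameter.*

By 1.2, only the implication from b) to c) needs proof. This occupies Chapters 2 and 3.

**1.8. The Tameness Proposition.** *The pair $(P,Q)$ is tame in each of the following cases.*

*1. Every terminal critical point of $P$ is preperiodic. Every terminal critical point of $Q$ either is preperiodic, or has no angle which is biaccessible for $P$.*

*2. No critical point in $J_P$ or $J_Q$ is recurrent, and the ray classes of terminal critical points are finite.*

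### 1.9. Proof of the Tameness Proposition: Case 1

The terminal ray classes are finite, by 1.1 a) and c). Suppose that $\alpha'\to\alpha$, and that the angles of $\alpha$ are not preperiodic. Then $\alpha$ is of type $Q$, and the only reduced walk beginning with $\alpha$ is $\alpha$ itself. So $\alpha'$ is of type $P$, and $O(a')$ contains an angle of $\alpha$. This is impossible, because $a'$ is preperiodic.

So all links in a cycle have preperiodic angles. These angles are not periodic, because a critical point in a Julia set is not periodic. By 1.1 c), the preperiod then decreases strictly along each arrow. Hence there is no cycle. ∎

### 1.10. Proof of the Tameness Proposition: Case 2

We regard the terminal ray classes as finite sets of angles. A *return* is a map from one of these into another, or into itself, which is a limit of maps $\sigma^{k_i}$ with $k_i\ge1$. Returns preserve both relations. By the continuity of $\sigma$, a composition of returns is a return.

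If $\alpha'\to\alpha$, then passing to a subsequence gives a return from the class of $\alpha'$ into that of $\alpha$. So a cycle gives a return $g=\lim\sigma^{k_i}$ from some class $E$ into itself. Replacing $g$ by a power, we can assume $g\circ g=g$. Then $z\in O(z)$ for all $z\in g(E)$.

It suffices to find an angle $a$ of a critical point with $a\in O(a)$, since that critical point is then recurrent. If $g(E)=E$, we already have one.

Otherwise, since $E$ is connected, some link joins an angle $e\notin g(E)$ to an angle $e'\in g(E)$. In the type of this link, $g(e)\sim g(e')=e'\sim e$. So, with $z=g(e)$, the pair $(z,e)$ is a nondegenerate link, and both its ends converge to $z$ under $\sigma^{k_i}$.

If some image of this link is degenerate, then an earlier image $(\sigma^sz,\sigma^se)$ is critical, and we take $a=\sigma^sz$.

If no image is degenerate, then $k_i\to\infty$, and we apply 1.5 at the times $k_i$. Along a subsequence it gives the same terminal link $(a,b)$ each time. Then $a$ is in the closure of the orbit of $z$, and $z\in O(a)$. So again $a\in O(a)$. ∎

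**1.11. Corollary.** *a) Suppose that each of $P$, $Q$ is either geometrically finite, or affinely conjugate to a real polynomial with real critical points. Then $P$ and $Q$ are topologically mateable if and only if there is no loop. In particular, this holds for all critically finite polynomials.*

*b) Suppose that no critical point in $J_P$ or $J_Q$ is recurrent. Then $P$ and $Q$ are topologically mateable if and only if there is no loop and the ray classes of the terminal critical points are finite.*

*In both cases, the ray classes of a mateable pair have uniformly bounded diameter.*

*Proof.* For a), we check Case 1 of 1.8. For a geometrically finite polynomial, all critical points in the Julia set are preperiodic, by definition.

For a real polynomial, the filled Julia set meets $\mathbf R$ in an interval, whose endpoints are mapped to endpoints. A ray landing at an interior point of this interval is distinct from its complex conjugate, which lands at the same point. So a real terminal critical point is mapped to an endpoint, and is preperiodic.

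Part b) follows from 1.2, 1.7 and Case 2 of 1.8. ∎

The real polynomials in a) can have any kind of recurrence, and can be infinitely renormalizable.

## Chapter 2. The Shallow Walk Theorem

### 2.1

A walk is *$\delta$-shallow* if every link of every image under $\sigma^n$ $(n\ge0)$ has length at least $\delta$. Tameness is not assumed in this chapter.

**The Shallow Walk Theorem.** *If, for some $\delta>0$, there are arbitrarily long $\delta$-shallow walks, then there is a loop.*

### 2.2. Outline of proof

We assume throughout the chapter that there is no loop. Averaging along the walks gives a measure on $\mathbf T$, in terms of which each of the two relations is an interval exchange (2.3–2.5). On a minimal piece, an iterate of $\sigma$ has a degree $\kappa$, and can be made piecewise affine with slope $\kappa$ (2.6). We obtain a contradiction for $\kappa\ge2$ in 2.7, and for $\kappa=1$ in 2.8–2.9.

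### 2.3. Transverse Measures

Take the ray classes which contain a critical point, or a vertex with more than two angles. Let $Z$ be the set of all angles in the full orbits of these classes. Then $Z$ is countable.

An angle $x\notin Z$ has at most one $P$-partner $\iota_Px\ne x$, and at most one $Q$-partner $\iota_Qx\neq x$. By 1.1 b), it has a partner of a given type exactly when $\sigma x$ does, and $\iota_P$, $\iota_Q$ commute with $\sigma$. Put $T=\iota_Q\iota_P$. Since there is no loop, $T$ has no periodic point.

A finite nonzero measure $\lambda$ on $\mathbf T$ is *transverse* if

- it has no atoms;
- for some $\delta'>0$, almost every $x$ has both partners, at distance at least $\delta'$ from $x$;
- it is preserved by $\iota_P$ and $\iota_Q$.

It is *minimal* if, in addition, almost every orbit of the group $\langle\iota_P,\iota_Q\rangle$ is dense in $\operatorname{supp}\lambda$. We use the coordinate $h(x)=\lambda[0,x)$, which is at most two-to-one on $\operatorname{supp}\lambda$.

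**2.4. Lemma.** *Let $\lambda$ be transverse, and let $A=\operatorname{supp}\lambda\setminus Z$.*

*a) The involutions $\iota_P$, $\iota_Q$ are defined and continuous on $A$, and preserve $A$.*

*b) In the coordinate $h$, each of them is given by finitely many reflections $u\mapsto t-u$ of intervals.*

*c) The measure $\lambda$ is a finite sum of minimal transverse measures $\lambda|J_i$, where the $J_i$ are disjoint finite unions of arcs.*

*Proof.* a) A limit of links of length at least $\delta'$ is again such a link, and partners are unique outside $Z$.

b) Cut $\mathbf T$ into finitely many arcs shorter than $\delta'$, with $0$ as a cut point. Given two of these, $I$ and $I'$, consider the points of $A\cap I$ whose $P$-partner is in $I'$. Since chords do not cross, $\iota_P$ reverses the order of these points.

If $x''\in A$ lies between two such points, then its chord is trapped between theirs. It is too long to end in $I$, so it ends in $I'$. Thus $\iota_P$ maps an interval of $A$ onto an interval of $A$, reversing order and preserving $\lambda$. The same holds for $\iota_Q$.

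c) By b), $T$ is an interval exchange in the coordinate $h$. An interval exchange splits into finitely many invariant finite unions of intervals, on each of which it is either periodic or has all but countably many orbits dense (**[K-H]**, §14.5). There is no periodic part. The involutions permute the remaining parts, and we take the $J_i$ to be their orbits. ∎

**2.5. Lemma.** *Under the hypothesis of the theorem, some iterate of $\sigma$ preserves a minimal transverse probability measure $\mu$.*

*Proof.* Let $\mathcal X$ be the set of $\delta$-shallow walks $(x_j)_{j\in\mathbf Z}$ in which $(x_0,x_1)$ has type $P$. It is compact. It is nonempty, as we see by taking a limit of longer and longer walks.

The shift $x_j\mapsto x_{j+2}$ commutes with $\sigma$, so some probability measure on $\mathcal X$ is invariant under both. By averaging, we make it invariant under the reversal $x_j\mapsto x_{1-j}$ also. Let $\mu_0$ be the distribution of $x_0$.

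If $\mu_0$ had an atom, Poincaré recurrence for the shift would give a reduced walk which repeats an angle. So it has none, and $\mu_0(Z)=0$. The symmetries of $\mathcal X$ now show that $\mu_0$ is transverse and $\sigma$-invariant.

Decompose $\mu_0$ by 2.4 c). The map $\sigma$ sends orbits of $\langle\iota_P,\iota_Q\rangle$ onto orbits. So it maps the support of each summand onto the support of a summand. Distinct supports meet in finite sets, and $\mu_0$ is invariant, so $\sigma$ permutes the summands. Take $\mu$ to be one of them, normalised. ∎

Replacing $P$, $Q$ by iterates does not change the two relations. So we assume from now on that $\sigma$ preserves $\mu$. Put $\Lambda=\operatorname{supp}\mu$.

**2.6. Lemma.** *There are an integer $\kappa\ge1$ and a $\sigma$-invariant transverse probability measure $\lambda$ with the following property. If $h$ is the coordinate of $\lambda$, then*
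$$b(x)=h(\sigma x)-\kappa h(x)$$
*is a step function on $\operatorname{supp}\lambda$. If $\kappa=1$, then $\lambda=\mu$.*

*Proof.* Let $\nu=\sigma^*\mu$ be the measure with $\nu(B)=\mu(\sigma B)$ whenever $\sigma|B$ is injective. It is transverse, and its support is $\sigma^{-1}\Lambda$. Since $\mu$ is invariant, $\mu\le\nu$.

So a $\mu$-typical orbit is dense both in $\Lambda$ and in the support of one of the summands $\nu|J$ given by 2.4 c). Hence, apart from finitely many points,
$$\Lambda=J\cap\sigma^{-1}\Lambda,\tag{1}$$
where $J$ is a finite union of arcs.

For $y\in\Lambda$, consider the number of preimages of $y$ in $\Lambda$. By 2.4 a), it is invariant under the involutions outside $Z$. By (1), it is a step function. So, by minimality, it is equal to a constant $\kappa\ge1$ apart from finitely many points.

For a probability measure $\lambda$ on $\Lambda$ without atoms, define
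$$\Phi\lambda=\kappa^{-1}(\sigma^*\lambda)|J .$$
This is again such a measure, and it is transverse if $\lambda$ is. We claim that $\Phi$ has a transverse fixed point. If $\kappa=1$, then $\Phi\mu=\mu$.

Now let $\kappa\ge2$. For $n\ge m$, the measure $\Phi^n\mu$ gives mass at most $\kappa^{-m}$ to any arc shorter than $d^{-m}$. So a weak limit $\lambda$ of the averages $n^{-1}\sum_{i<n}\Phi^i\mu$ has no atoms. It gives no mass to $\partial J$, so $\Phi\lambda=\lambda$. It gives no mass to $Z$, so it is transverse, by 2.4 a).

A fixed point of $\Phi$ is $\sigma$-invariant, and satisfies $\lambda(\sigma B)=\kappa\lambda(B)$ for all short arcs $B\subset J$. This gives the statement about $b$. ∎

### 2.7. Proof of the Shallow Walk Theorem: the case $\kappa\ge2$

We work on $A=\operatorname{supp}\lambda\setminus Z$, which is invariant under $\sigma$ and $T$. Put
$$t_n(x)=h(T^nx)-h(x).$$
By 2.4 b) and 2.6, the functions $t_1$ and $b$ take finitely many values. These generate a subgroup $\Gamma\cong\mathbf Z^r$ of $\mathbf R$. Fix a norm on $\mathbf R^r$, and use it to measure elements of $\Gamma$.

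Each $t_n$ takes finitely many values, all in $\Gamma$. Put $M_n=\max\|t_n\|$ and $B=\max\|b\|$. Since $\sigma$ commutes with $T$,
$$t_n(\sigma x)=\kappa\,t_n(x)+b(T^nx)-b(x).$$
Because $\kappa$ is an integer, multiplication by $\kappa$ preserves $\Gamma$ and multiplies norms by $\kappa$. So $\kappa M_n\le M_n+2B$, that is,
$$M_n\le \frac{2B}{\kappa-1}\quad\text{for all }n.$$

A bounded subset of a lattice is finite. So, for any $x\in A$, the sequence $h(T^nx)$ takes finitely many values. Then $x$ is periodic under $T$, a contradiction.

### 2.8. The case $\kappa=1$: Hairpins

Now $\lambda=\mu$ is minimal. In the coordinate $h$, on a circle $C$ of length one, $\sigma$ becomes an interval exchange $F$ which commutes with both involutions.

Each point of $C$ has two one-sided *germs*. Write $\bar g$ for the germ opposite to $g$. The maps $\iota_P$, $\iota_Q$, $F$ act bijectively on germs. Each commutes with $g\mapsto\bar g$, except at finitely many germs.

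The dihedral group generated by the involutions acts freely on germs. Indeed, an odd word exchanges left and right, and a nontrivial power of $T$ which fixed a germ would fix an interval. So each orbit is a *line* $(g_i)_{i\in\mathbf Z}$ of distinct germs, in which consecutive terms are exchanged by $\iota_P$ and $\iota_Q$ alternately.

A line is a *hairpin* if there is an integer $c$ such that $\bar g_i=g_{c-i}$ for all sufficiently large $i$.

**Lemma.** *The set of hairpins is finite and nonempty.*

*Proof.* Suppose that a hairpin meets no discontinuity of either involution. Then the relation $\bar g_i=g_{c-i}$ propagates to all $i$. In the middle of the line, we obtain a germ $g$ with $\bar g=\iota_Pg$ or $\bar g=\iota_Qg$. By 2.4 b), there are only finitely many such germs, and finitely many discontinuities. So there are finitely many hairpins.

To find one, take the cylinder $C\times[-1,1]$. Glue its top circle to itself by $\iota_P$, and its bottom circle by $\iota_Q$. Since chords do not cross, each circle becomes a finite tree, and the cylinder becomes a sphere.

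The vertical segments give a measured foliation of this sphere. Its regular leaves correspond to orbits of the involutions, so it has a dense leaf. Its singularities are the vertices $v$ of the two trees with valence $p(v)\ne2$, and $v$ has $p(v)$ prongs. Summing over both trees,
$$\sum_v\,(2-p(v))=4 .$$

Let $\Sigma$ be the finite graph formed by the singularities and all leaves which join singularities. A cycle in $\Sigma$ would separate the sphere, contradicting the existence of a dense leaf. So each component $Y$ of $\Sigma$ is a tree. If $p(Y)$ is the number of infinite half-leaves leaving $Y$, it follows that
$$2-p(Y)=\sum_{v\in Y}(2-p(v)).$$

Hence $p(Y)\le1$ for some $Y$. If $p(Y)=0$, the leaves near $Y$ are closed, which is impossible. So exactly one infinite half-leaf leaves $Y$. Nearby leaves come in along one side of it, pass round $Y$, and go out along its other side. The germs met on this route form a hairpin. ∎

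### 2.9. Proof of the Shallow Walk Theorem: the case $\kappa=1$

The map $F$ commutes with $g\mapsto\bar g$ except at finitely many germs. So if $(g_i)$ is a hairpin with constant $c$, then $(Fg_i)$ is a hairpin with the same constant.

By 2.8, some power $F^n$ maps a hairpin to itself. Doubling $n$ if necessary, we have $F^ng_i=g_{i+m}$ for some $m$ and all $i$. Then, for large $i$,
$$g_{c-i-m}=\bar g_{i+m}=F^n\bar g_i=g_{c-i+m}.$$

So $m=0$. Then $F^n$ fixes a germ, and hence is the identity on an interval. This gives uncountably many fixed points of $\sigma^n$, a contradiction. The Shallow Walk Theorem is proved. ∎

## Chapter 3. Proof of the Loop Theorem

### 3.1. Outline of proof

In this chapter, $(P,Q)$ is tame and there is no loop. We have to bound the number of links in a reduced walk.

A walk is *persistent* if all its images under the maps $\sigma^n$ are reduced. We show that a long persistent walk eventually stays away from the terminal links (3.2), and therefore becomes shallow (3.3). Walks which are not persistent are dealt with in 3.4 and 3.5.

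Fix $N\ge1$, at least as large as the number of angles in any terminal ray class. A finite walk is *long* if it has at least $2N$ links. Any link of a long walk, suitably oriented, begins a subwalk of $N$ links. Subwalks may be read in either direction.

**3.2. Lemma.** *For each terminal link $\alpha$ there is $\eta_\alpha>0$ with the following property. Let $X$ be long and persistent. Then, for all sufficiently large $n$, no subwalk of $\sigma^nX$ with $N$ links begins with a link which has the type of $\alpha$ and has its ends within $\eta_\alpha$ of those of $\alpha$.*

*Proof.* The relation $\to$ has no cycle. So we can assume, by induction, that the lemma holds for all $\alpha'$ with $\alpha'\to\alpha$.

Suppose it fails for $\alpha$. Then, for each $i$, there is a long persistent walk $X_i$ such that, for arbitrarily large $n$, a subwalk of $\sigma^nX_i$ with $N$ links begins within $1/i$ of $\alpha$. Let $m_i$ be a time after which the inductive hypothesis applies to $X_i$, for all $\alpha'\to\alpha$. Choose one of these times $n=n_i$ so large that every link of $X_i$ has length at least $\varepsilon_0$ at some time in $[m_i,n_i)$. This is possible by the remark after 1.5.

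Passing to a subsequence, the chosen subwalks converge to a walk with $N$ links which begins with $\alpha$. The limit lies in the ray class of $\alpha$, which has at most $N$ angles and no loop. So it is not reduced. Let $(e,e)$ be its first degenerate link. The part before this link is a reduced walk, which begins with $\alpha$ and ends at $e$.

The corresponding links of $\sigma^{n_i}X_i$ have lengths $\varepsilon_i>0$ tending to zero. Orient each of them so that it begins a subwalk of $N$ links, and apply 1.5. After passing to a further subsequence, we obtain times $s_i\ge m_i$ and a single terminal link $\alpha'=(a',b')$ with two properties.

First, $e\in O(a')$. Also $\alpha'$ has the type of $(e,e)$, which differs from the type of the preceding link. So $\alpha'\to\alpha$.

Second, a subwalk of $\sigma^{s_i}X_i$ with $N$ links begins within $\varepsilon_i$ of $\alpha'$. As soon as $\varepsilon_i<\eta_{\alpha'}$, this contradicts the choice of $m_i$. ∎

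**3.3. Lemma.** *The number of links in a persistent walk is bounded.*

*Proof.* Let $\eta>0$ be less than $\varepsilon_0$ and all the $\eta_\alpha$. Let $X$ be long and persistent. By 1.5 and 3.2, every link of $\sigma^nX$ has length at least $\eta$ for all large $n$. So some image of $X$ is $\eta$-shallow. Since $\eta$ does not depend on $X$, the Shallow Walk Theorem gives the bound. ∎

**3.4. Lemma.** *No ray class containing a critical point is mapped into itself by an iterate of $\sigma$.*

*Proof.* Suppose that $f=\sigma^k$ maps such a class $E$ into itself. Then $f$ acts on the tree $E$, sending edges to edges and preserving the type of each vertex.

The class $E$ contains a critical link, and $\sigma$ is injective on periodic angles. So, by 1.1 c), $E$ contains no periodic angle, and $f$ fixes no vertex. We now use the standard construction of an axis.

Choose a vertex $u$ for which the distance $m$ from $u$ to $fu$ is least. Then $m$ is even, and $m\ge2$. Let $u=u_0,u_1,\dots,u_m=fu$ be the path between them. Its image has $m$ edges and joins $fu$ to $f^2u$. By the minimality of $m$, the image does not backtrack.

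There is no backtracking where the two paths meet, either. For otherwise $fu_1=u_{m-1}$, and $u_1$ is moved a distance $m-2$. The same argument applies at each $f^ju$.

So the successive images of the path form an infinite path without backtracking, which $f$ shifts along itself. Its edges form an infinite persistent walk, contradicting 3.3. ∎

### 3.5. End of proof of the Loop Theorem

Let $X$ be a reduced walk with $L$ links. We iterate it, shortening it as necessary to keep it reduced.

A link becomes degenerate only if it was critical at the previous step. A reduced walk contains at most one link at any given critical point. Whenever a critical link appears, we discard it and keep the longer of the two remaining pieces. This at most halves the number of angles.

By 3.4, the forward orbit of the ray class of $X$ meets each critical point at most once. So we discard a link at most $2d-2$ times. What remains is a persistent subwalk of $X$ with at least
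$$2^{-(2d-2)}(L+1)-1$$
links. By 3.3, $L$ is bounded independently of $X$. So the ray classes are trees of uniformly bounded diameter. ∎

### 3.6. Remark

The Loop Theorem does not cover all polynomials with locally connected Julia sets. It says nothing when a terminal critical point has an infinite ray class, or when the relation $\to$ has a cycle. Nor does it assert that the topological mating is conjugate to a rational map.

What holds without restriction is the Shallow Walk Theorem. With 1.5, it shows that, in the absence of loops, arbitrarily long persistent ray connections must pass arbitrarily close to terminal critical points.
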